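\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defth}[theorem]{Definition-Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\SM}{\mathcal S_{\rm M}}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\fd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\diam}{diam}

\title{Mabuchi--Liouville gravity as a scaling limit of random planar maps}
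\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lacoin, Rhodes and Vargas constructed a path integral for the Liouville action perturbed by the Mabuchi K-energy. They conjectured that it describes large random planar maps coupled to a boson with a background charge and no zero mode. We prove such a limit theorem on the sphere, with the boson discretized as the height function of the six-vertex model. For $\gamma\in[\sqrt{8/3},2)$, the weighted quadrangulations converge under uniformization, as metric measure spaces, to the Mabuchi--Liouville sphere. Their counting exponent is the predicted string susceptibility, including the quantum correction $(1-\gamma^2/4)^{-1}$. The proof has two parts. In the continuum, we identify the exponential of the quantum K-energy with the conditional expectation of a renormalized product over a conformal loop ensemble. On planar maps, we show that the corresponding product converges and is uniformly integrable, although its largest factors lie exactly at the threshold for exponential moments of the nesting.
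\end{abstract}

{\footnotesize
\noindent{\bf Key words or phrases:} $2d$ quantum gravity, quantum Mabuchi K-energy, random planar maps, six-vertex model, conformal loop ensemble, Gaussian multiplicative chaos.

\noindent{\bf MSC subject classifications:} 60D05, 81T40, 05C80, 82B20.}

\tableofcontents

\section{Introduction and motivations}

This paper derives \textbf{Mabuchi--Liouville gravity} from a model of random planar maps. Large maps decorated by conformal matter should converge to Liouville quantum gravity (LQG). This is now known in several cases, among them uniform triangulations \cite{HS} and Fortuin--Kasteleyn (FK) maps \cite{S,DMS,O1}. Much less is understood when the matter is not conformal. Ferrari, Klevtsov and Zelditch \cite{FKZ} found that a small mass produces a new term in the gravitational action, the Mabuchi K-energy of K\"ahler geometry. Their basic example is the massless limit of a boson with background charge $q$,
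\begin{equation}\label{boson}
\mathcal Z_q(g)=\int_{\{\int X\,{\rm dv}_g=0\}}\exp\Big(-\frac1{4\pi}\int\big(|\dd X|_g^2+iqK_gX\big){\rm dv}_g\Big)DX .
\end{equation}
The constraint on the average of $X$ is all that remains of the mass. It breaks conformal invariance because it involves the volume form.

Lacoin, Rhodes and Vargas \cite{LRV} constructed the corresponding path integral $e^{-\beta\SM-\mathcal S_{\rm L}}D\varphi$ for genus $\mathbf h\ge2$ and $\gamma<1$. They discovered that the entropy term of the K-energy has to be multiplied by $(1-\gamma^2/4)^{-1}$. In their Appendix D they conjectured that triangulations weighted by \eqref{boson} converge to this theory, with\footnote{The value of $\beta$ printed in the 2018 arXiv version of \cite{LRV} has $4\pi$ in place of $2$. Integrating out $X$ in \eqref{boson} gives the factor $\exp(-\frac{q^2}{16\pi}\iint K_gG_gK_g)$, where $G_g$ is the Green function, and this leads to \eqref{param}.}
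\begin{equation}\label{param}
\gamma=\sqrt{4+q^2}-q,\qquad \beta=\tfrac12q^2(\mathbf h-1).
\end{equation}
Later work has sharpened the tail estimates behind the construction in hierarchical models \cite{BV,CHM}. We know of no model of planar maps that has been shown to converge to the Mabuchi--Liouville theory, in any genus.

We study the following discretization of \eqref{boson}. Let $\cQ$ be a rooted quadrangulation of the sphere with $A$ vertices. Its curvature $K(v)=1-\deg(v)/4$ has total mass $2$. A height function is an integer function $h$ on the vertices, taken up to an additive constant, that changes by $\pm1$ along each edge. A face is flat if $h$ takes only two values on it. For $\theta\in(0,\pi/3]$ and $\mathbf c=2\cos(\theta/2)$, set
\begin{equation}\label{sixv}
\mathcal Z(\cQ)=\sum_h\mathbf c^{\,\#\{\text{flat faces}\}}\exp\Big(i\theta\sum_vK(v)\big(h(v)-\bar h\big)\Big),\qquad \bar h=\frac1A\sum_vh(v).
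\end{equation}
The first factor is the weight of the six-vertex model. On the square lattice, $\sqrt{\pi(\pi-\theta)}\,h$ converges to the free field $X$ \cite{DKLM}. Thus \eqref{sixv} discretizes \eqref{boson} with $q=\theta/\sqrt{\pi(\pi-\theta)}$. Heights coupled to curvature are classical in the matrix model literature \cite{K}; the term that matters here is $\bar h$.

The number $\mathcal Z(\cQ)$ is positive. Our main result (Definition-Theorem \ref{main}) is that \textbf{large quadrangulations weighted by $\mathcal Z(\cQ)$ converge to the Mabuchi--Liouville sphere with the parameters \eqref{param}}. Neither the K-energy nor its quantum correction is put into the model. Both appear in the limit, and the correction can also be read off the counting exponent.

The Baxter--Kelland--Wu correspondence \cite{BKW} turns \eqref{sixv} into an FK map in which a loop enclosing a fraction $a$ of the vertices has weight $2\cos(\theta(1-2a))$ instead of $2\cos\theta$. The resulting density diverges like a power of the size, and all scales contribute to it. We handle it with three ingredients.
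\begin{itemize}
\item[(1)] An identity in the continuum. Averaging the renormalized product of these weights over a conformal loop ensemble (CLE) gives $e^{-\beta\SM}$. The Coulomb term of $\SM$ comes from the Gaussian limit of the six-vertex model. The entropy term arises because loops are cut off by their quantum area and not by their diameter. This part uses a nesting field in the sense of \cite{MWW}. The factor $(1-\gamma^2/4)^{-1}$ comes from a Brownian occupation time, as it does in the Weyl law of \cite{BW}.
\item[(2)] Concentration of the total area enclosed by the small loops of a planar map, with an error that is summable over scales. It rests on a finite range property of the nesting depth in Sheffield's encoding \cite{S}.
\item[(3)] Uniform integrability. A loop that bisects the map has weight $2$, which is exactly the threshold in the nesting statistics of \cite{BBD,Bu,CCM}. We show that the loops close to bisecting form a single chain, and compare their perimeters with a killed recurrent random walk.
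\end{itemize}

We do not obtain the conjecture of \cite{LRV} word for word. It was stated in genus $\mathbf h\ge 2$, for a continuum boson on triangulations of a fixed size. We work on the sphere, use the lattice boson \eqref{sixv}, and condition the size to be at least $m$. We also use four recent preprints on the unweighted models \cite{O1,O2,DKLM,BDS}, whose results are stated in Section \ref{inputs}. They account for the restrictions on the genus and on $\theta$.

\subsection*{Organization of the paper}
Section \ref{back} fixes notation and states the results that we use. Section \ref{secmain} states the main theorem and reduces it to Theorems \ref{cont} and \ref{disc}. The first is proved in Section \ref{seccont}, the second in Sections \ref{secdisk} and \ref{secui}. Appendix \ref{app} contains the computations with generating functions.

\section{Background and notations}\label{back}

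\subsection{Conventions}
We fix $\theta=\pi b$ with $0<b\le1/3$, and set
\begin{gather*}
n=2\cos\theta,\qquad x=\frac1{\sqrt{8(n+2)}},\qquad \gamma^2=4(1-b),\qquad q=\frac2\gamma-\frac\gamma2,\qquad Q=\frac2\gamma+\frac\gamma2,\qquad \beta=-\frac{q^2}2,\\
\rho=\frac4{\gamma^2},\qquad J=\rho-1=\frac{q^2}b,\qquad w(a)=\frac{\cos(\theta(1-2a))}{\cos\theta},\qquad \sigma=w'(0)=2\theta\tan\theta .
\end{gather*}
On $[0,1]$ we have $w(a)=w(1-a)$ and $1\le w(a)\le\min(e^{\sigma a},2/n)$. The letters $c,C$ denote deterministic constants that may change from line to line, with $c>0$. We write $f\asymp g$ if $cg\le f\le Cg$.

\subsection{Loops and disks}
A \emph{decoration} of $\cQ$ is a choice of one diagonal in each face. It cuts $\cQ$ into triangles, each with a base (the diagonal) and an apex. The curves that cross the edges of $\cQ$ and avoid the diagonals form disjoint loops. A loop $\ell$ splits the vertices into two sides. We write $|\ell|$ for the size of the smaller side, and
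\[
a_\ell=|\ell|/A,\qquad W=\prod_\ell w(a_\ell),\qquad \Sigma_y=\sum_\ell|\ell|\ind_{\{|\ell|\le y\}} .
\]
Let $\sZ$ be the measure that gives a rooted decorated quadrangulation the weight $x^{\#\text{triangles}}n^{\#\text{loops}}$. Conditioned on $A$, it is the law of the self-dual FK map with cluster weight $n^2$.

A \emph{disk} of perimeter $p$ is a rooted planar map whose root face has degree $p$ and whose other faces are triangles, each crossed by a loop that avoids the root face. For $p=0$ it is a single vertex. Its \emph{volume} $A$ is its number of vertices. If it has $T$ triangles, then $A=1+(T+p)/2$ by Euler's formula. In a disk, $|\ell|$ always means the number of vertices inside $\ell$, and $\Sigma_y$ is defined accordingly. Let $F_p$ be the total weight of the disks of perimeter $p$, and $\P_p$ the normalized law.

Removing the ring of triangles crossed by a loop of $\cQ$ leaves two disks $\fd,\fd'$, with perimeters $p,p'$. Summing over the loops and over the two orders of the disks, we have
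\begin{equation}\label{cut}
\sZ\Big[\frac{\sum_\ell f(\fd,\fd')}{4(A-2)}\Big]=n\sum_{p+p'\ge1}\frac{x^{p+p'}}{p+p'}\binom{p+p'}pF_pF_{p'}\;\E_p\otimes\E_{p'}[f]
\end{equation}
for every $f\ge0$ that does not depend on the roots. If $\fd$ has $T$ triangles, the degrees in $\cQ$ of its vertices add up to $2T+p+p'$. Hence
\begin{equation}\label{GB}
\sum_{v\in\fd}K(v)=1+\frac{p-p'}4 .
\end{equation}

\begin{lemma}\label{bkw}
$\mathcal Z(\cQ)$ is the sum of $n^{\#\mathrm{loops}}\,W$ over the decorations of $\cQ$.
\end{lemma}
\begin{proof}
Choose a side $\fd_\ell$ of each loop, and expand $nw(a_\ell)=\sum_{\epsilon_\ell=\pm1}\exp(i\theta\epsilon_\ell(1-2A(\fd_\ell)/A))$. Through $h=\sum_\ell\epsilon_\ell\ind_{\fd_\ell}$, the signs correspond to the height functions that are constant along the chosen diagonals. By \eqref{GB},
\[
\sum_\ell\epsilon_\ell\Big(1-\frac{2A(\fd_\ell)}A\Big)=\sum_vK(v)(h(v)-\bar h)+\frac14\sum_{\text{triangles}}\big(h(\text{apex})-h(\text{base})\big).
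\]
Now fix $h$ and sum over the diagonals. A face that is not flat allows one diagonal, which contributes $0$ to the last term. A flat face allows two, which contribute $\pm\frac12$ and give the factor $\mathbf c$.
\end{proof}

\subsection{The quantum K-energy on the sphere}
Let $X$ be the Gaussian free field (GFF) with zero average on the round sphere $\Sp$. Its covariance is $2\pi G(x,y)=-\ln d(x,y)+C$, where $d$ is the chordal distance. With $X_\eps$ the circle average, the chaos and the derivative chaos are
\[
\cG=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma X_\eps}\,{\rm dv},\qquad \cD=\lim_{\eps\to0}(\gamma X_\eps+\gamma^2\ln\eps)\,\eps^{\gamma^2/2}e^{\gamma X_\eps}\,{\rm dv}.
\]
The second limit is taken against test functions; its existence is recovered in Section \ref{secent}. Put $\mu=\cG/\cG(\Sp)$. In genus $0$ and at unit area, the quantum K-energy of \cite[Section 3]{LRV} is
\begin{equation}\label{SM}
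\SM=-8\pi\iint G\,\dd\mu\,\dd\mu+\frac2{1-\gamma^2/4}\Big(\frac{\cD(\Sp)}{\cG(\Sp)}-\ln\cG(\Sp)\Big).
\end{equation}
The Liouville path integral at unit area is the law of $\mu$ under the infinite measure $\cG(\Sp)^{2Q/\gamma}\dd\P$. By \cite[Theorem 1.2]{AHS}, it is a multiple of the measure obtained by embedding the unit area quantum sphere of \cite{DMS} according to Haar measure on the M\"obius group. We write $\mathrm{QS}$ for the law of this quantum sphere. After division by the M\"obius group, the path integral of \cite{LRV} is therefore $e^{-\beta\SM}\,\dd\mathrm{QS}$.

Let $\Gamma$ be an independent nested whole-plane $\mathrm{CLE}_{16/\gamma^2}$. Its law is M\"obius invariant \cite{GMQ}. The two sides of a loop are defined by the parity of the winding number, and $a_\ell$ is the smaller of their $\mu$-masses. By \cite{SSW}, the mean number of loops around a point per unit of logarithmic scale is
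\begin{equation}\label{ssw}
\varsigma=\frac{b}{\pi(1-b)\tan\theta},\qquad\text{so that}\qquad \sigma\varsigma=2q^2 .
\end{equation}

\subsection{Results on the unweighted models}\label{inputs}
Cut each face of $\cQ$ into four equilateral triangles meeting at its centre. Uniformize this surface so that three independent area samples go to $0,1,\infty$. Let $\mathcal X(\cQ)$ be the pair formed by the image of the normalized area and by the set of triples $(u,v,\mathfrak a_A\,{\rm dist}(u,v))$. Here $u,v$ are vertices of the map associated with $\cQ$ by Tutte's bijection, ${\rm dist}$ is its graph distance, and $\mathfrak a_A$ is the deterministic factor provided by (A) below. We use the weak and Hausdorff topologies. Convergence of loops means that, for each $r>0$, the loops of diameter larger than $r$ can be matched one to one with loops that are uniformly close up to parametrization.
\begin{itemize}
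\item[(A)] \cite[Theorem 1.1]{O1}. Under $\sZ(\cdot\,|A=N)$, as $N\to\infty$, $\mathcal X(\cQ)$ converges in law to the area and the LQG metric of a sample of $\mathrm{QS}$, embedded by three area samples. Jointly, the loops converge to the independent ensemble $\Gamma$, and the largest diameter of a triangle tends to $0$.
\item[(B)] \cite{O2}; see \cite{KS} for FK-Ising. Let $\Gamma^\delta$ be the loops of the critical square lattice FK model with cluster weight $n^2\in[1,4)$, drawn so that the primal and dual vertices together form $\delta\mathbb Z^2$. Then $\Gamma^\delta$ converges in law to $\Gamma^0:=\Gamma$.
\item[(C)] \cite[Sections 2 and 3.2]{DKLM}. Let $f$ be smooth, with compact support and zero integral. Let $f(\ell)$ be its integral over the lattice cells inside $\ell$. Then
\[
\lim_{\delta\to0}\E\prod_{\ell\in\Gamma^\delta}\frac{\cos(\theta-f(\ell))}{\cos\theta}=\exp\Big(\frac1{2\pi(\pi-\theta)}\iint\ln|y-z|\,f(y)f(z)\,\dd y\,\dd z\Big).
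\]
\item[(D)] \cite[Corollary 1.2]{BDS}. $F_p\sim c\,(2x)^{-p}p^{b-2}$ as $p\to\infty$.
\end{itemize}

\section{The scaling limit}\label{secmain}

\begin{defth}[Mabuchi--Liouville limit]\label{main}
Let $\theta\in(0,\pi/3]$, $\gamma^2=4(1-\theta/\pi)$ and $\beta=-q^2/2$.
\begin{description}
\item[1) Finite mass:] $\mathrm{QS}$-almost surely, $\SM$ has the same value for almost every embedding. The measure $e^{-\beta\SM}\dd\mathrm{QS}$ is finite. We call its normalization $\mathrm{ML}$ the Mabuchi--Liouville sphere.
\item[2) Enumeration:] As $m\to\infty$,
\[
\sum_{\cQ\,:\,A\ge m}(8\mathbf c^2)^{-A}\,\mathcal Z(\cQ)=m^{-1+o(1)} .
\]
\item[3) Scaling limit:] Sample a rooted quadrangulation $\cQ$ with probability proportional to its term in this sum. As $m\to\infty$, $\mathcal X(\cQ)$ converges in law to the area and the LQG metric of a sample of $\mathrm{ML}$, embedded by three area samples.
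\end{description}
\end{defth}

\subsection{String susceptibility}
According to \cite[Section 3.1]{LRV}, the area $y$ has density proportional to $y^{\mathbf s-1}$ at zero cosmological constant, where
\[
\mathbf s=\frac{2Q}\gamma(\mathbf h-1)-\frac{2\beta}{1-\gamma^2/4}.
\]
For our parameters $\mathbf s=-(1+\rho)+J=-2$. Rooting multiplies the count by the area, so the sum in part 2) should behave like $m^{\mathbf s+1}=m^{-1}$, and it does. Pure Liouville gravity gives $m^{-\rho}$. The classical K-energy would give $m^{-\rho+q^2}$, which is also different.

\subsection{Two technical results}
\begin{theorem}\label{cont}
For the GFF $X$ and the independent ensemble $\Gamma$, the limit
\[
W_\infty=\lim_{\eps\to0}\eps^{J}\prod_{\ell\in\Gamma:\,a_\ell>\eps}w(a_\ell)\in(0,\infty)
\]
exists in probability. There is a constant $C\in(0,\infty)$ such that $\E[W_\infty|X]=Ce^{-\beta\SM}$.
\end{theorem}

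\begin{theorem}\label{disc}
Let $\cA_m=\{m\le A\le2m\}$. There is a nondecreasing function $(d_y)_{y>0}$ with the following properties.
\begin{itemize}
\item[(i)] $\sZ(A\ge m)\asymp m^{-\rho}$ for $m\ge1$.
\item[(ii)] For every $\delta>0$,
\[
\lim_{\eps\to0}\limsup_{m\to\infty}\;m^\rho\,\sZ\Big(\cA_m,\ |\Sigma_y/A-d_y|>\delta\text{ for some }y=2^{-i}\eps m,\ i\ge0\Big)=0 .
\]
\item[(iii)] With $W_m=We^{-\sigma d_m}$, the quantity $m^\rho\,\sZ[W_m;\cA_m]$ is bounded, and
\[
\lim_{K\to\infty}\limsup_{m\to\infty}\;m^\rho\,\sZ[W_m;\,W_m>K,\ \cA_m]=0 .
\]
\end{itemize}
\end{theorem}

\subsection{Proof of Definition-Theorem \ref{main} using Theorems \ref{cont} and \ref{disc}}
The product in Theorem \ref{cont} does not depend on the embedding, and $\Gamma$ is M\"obius invariant. By absolute continuity, the theorem therefore holds under $\mathrm{QS}$, for almost every embedding. This proves the first assertion of part 1).

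Let $\sZ_m=\sZ(\cdot\,|A\ge m)$. By (i), $A/m$ is tight. Take a subsequence along which it converges in law to some $\mathsf a\ge1$. By (A), we may couple everything so that $(\mathcal X(\cQ),\text{loops},A/m)$ converges almost surely, with $\mathsf a$ independent of the limiting surface and of $\Gamma$. Winding numbers are stable under uniform convergence, and $\mu$ gives no mass to the loops. So the areas of the two sides of each macroscopic loop converge. By \eqref{GB}, the fraction of the vertices on one side differs from the fraction of the total degree by $O((1+|p-p'|)/m)$. By \eqref{cut} and (D), the maps of $\cA_m$ containing a loop with $|p-p'|>m^{2/3}$ have mass at most $Ce^{-cm^{1/3}}$. Hence the macroscopic $a_\ell$ converge.

Outside the event in (ii), with $\delta\le 1$, each dyadic scale below $\eps m$ contributes at most $C$ to $\sum a_\ell$; here we use $d_{2y}-d_y\le C$, from Proposition \ref{diskconc}. Thus $\sum_{|\ell|\le\eps m}a_\ell^2\le C\eps$, and
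\[
\ln W=\sigma d_{\eps m}+\sum_{a_\ell>\eps m/A}\ln w(a_\ell)+O(\delta+\eps).
\]
The sum is monotone in its threshold. Theorem \ref{cont} therefore gives
\begin{equation}\label{twolim}
\ln W-\sigma d_{\eps m}+J\ln\eps\longrightarrow\ln(\mathsf a^JW_\infty)
\end{equation}
in probability, as $m\to\infty$ and then $\eps\to0$. The second limit is uniform over subsequences, because $\mathsf a\ge 1$ is independent of $(\mu,\Gamma)$.

Compare \eqref{twolim} at $\eps$ and at $u\eps$, for a fixed $u>0$. We find that $\limsup_m|\sigma(d_{u\eps m}-d_{\eps m})-J\ln u|$ tends to $0$ with $\eps$. This quantity does not depend on $\eps$, so it vanishes. Thus $e^{\sigma d_m}$ is regularly varying with index $J$, and \eqref{twolim} becomes $W_m\to\mathsf a^JW_\infty$.

Since $J-\rho=-1$, (iii) and Potter's bound give $\sZ_m[W_m;\cA_{2^jm}]\le C2^{-j/2}$. Together with the second half of (iii), this makes $W_m$ uniformly integrable under $\sZ_m$. For bounded continuous $f$ we conclude that, along the subsequence,
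\[
\sZ_m\big[W_m\,f(\mathcal X)\big]\longrightarrow C\,\E[\mathsf a^J]\;\mathrm{QS}\big[e^{-\beta\SM}f\big].
\]
For $f=1$ the limit is finite and bounded below, which completes part 1). It also gives $\sZ[W;A\ge m]\asymp e^{\sigma d_m}m^{-\rho}$. This is part 2), by Lemma \ref{bkw} and $x^{-2}=8\mathbf c^2$. After normalization the limit does not depend on the subsequence, which is part 3).\qed

\section{The K-energy as an average over loops: proof of Theorem \ref{cont}}\label{seccont}

\subsection{Concentration of small loops}
For a loop $\ell$ and a measure $\nu$ in the plane, $\nu(\ell)$ denotes the mass inside $\ell$.

\begin{lemma}\label{rsw}
The following hold for $\Gamma^\delta$, uniformly in $\delta\ge0$, $r>\delta$, $L\ge2$ and $z$.
\begin{itemize}
\item[(a)] If $U\ge0$ depends on the loops contained in $B(z,r)$ and $V\ge0$ on the loops avoiding $B(z,Lr)$, then $|\E[UV]-\E U\,\E V|\le CL^{-c}\,\E U\,\E V$.
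\item[(b)] Some loop joins $B(z,r)$ to $\partial B(z,Lr)$ with probability at most $CL^{-c}$.
\item[(c)] The number of loops of diameter at least $r$ that meet $B(z,r)$ has bounded exponential moments of every order.
\end{itemize}
\end{lemma}
\begin{proof}
By (B) it suffices to take $\delta>0$. The crossing estimates for the FK model \cite{DST,DM} give (b), and give (a) for arbitrary functions of the edges in the two regions. They also give a uniform exponential tail for the number of loop arcs crossing an annulus of fixed shape. For (c), cut $B(z,2r)$ into cells of side $r/k$, and let $\mathcal N'$ be the sum over the cells of the number of crossings of an annulus of size $r/k$ around the cell. By (a) and H\"older's inequality over a bounded number of classes of well separated cells, $\E e^{c\mathcal N'}\le C^{k^2}$. Each loop counted in (c) contributes at least $ck$ to $\mathcal N'$, and $k$ is arbitrary. If $r<k\delta$, the count is at most $Ck^2$.
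\end{proof}

Call $\nu$ \emph{regular} if its mass is at most $1$ and $\nu(B(z,r))\le Hr^\alpha$ for all $z$ and all $r>\delta$, for some $H,\alpha>0$. The constants below depend on $\nu$ only through $H$ and $\alpha$.

\begin{lemma}\label{conc}
Let $\nu$ be regular, $r\le1$ and $\Lambda>1$. Let $f$ be a deterministic function on loops, with $|f(\ell)|\le\nu(\ell)$, that vanishes unless $r/\Lambda\le\diam\ell\le r$. Then $Y=\sum_{\ell\in\Gamma^\delta}f(\ell)$ satisfies $\E\exp(r^{-c}|Y-\E Y|)\le C_\Lambda$. It also has bounded exponential moments of every order.
\end{lemma}
\begin{proof}
Tile the plane by squares $S$ of side $r$, and assign each loop to a square that it meets. Then $Y=\sum Y_S$ with $|Y_S|\le\nu_S\mathcal N_S$. Here $\nu_S\le Cr^\alpha$ is the mass within distance $r$ of $S$, $\sum\nu_S\le C$, and $\mathcal N_S$ has all exponential moments. Jensen's inequality gives the last claim, so we may assume that $r$ is small.

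Split the squares into $L^2$ classes, each with spacing $Lr$. If $|u|\nu_S\le1$, we apply Lemma \ref{rsw}(a) to the positive and negative parts of $e^{u(Y_S-\E Y_S)}-1$. Given the other variables of its class, $e^{u(Y_S-\E Y_S)}$ then has mean at most $1+Cu^2\nu_S^2+CL^{-c}|u|\nu_S$. Take $u=tL^2$ and use H\"older's inequality over the classes:
\[
\E e^{t(Y-\E Y)}\le\exp\big(Ct^2L^2r^\alpha+C|t|L^{-c}\big).
\]
It remains to choose $L=\lceil r^{-\alpha/4}\rceil$ and to take for $|t|$ a small power of $1/r$.
\end{proof}

Sum over dyadic scales using H\"older's inequality. For the loops of diameter at most $r\le1$, both the centred sum of $\nu(\ell)$ and the sum of $\nu(\ell)^2$ have bounded exponential moments of every order. Both tend to $0$ in probability with $r$, uniformly in $\delta$. Moreover $\ln w(a)=\sigma a+O(a^2)$ near $0$, and $|w(a)|\le \min(2/n,e^{\sigma a+Ca^2})$ on $\mathbb R$. In view of \eqref{ssw}, for a regular probability measure $\nu$ with support in a fixed ball, the limit
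\[
\cW(\nu)=\lim_{r\to0}r^{2q^2}\prod_{\ell\in\Gamma:\,\diam\ell>r}w(\nu(\ell))
\]
exists in probability, is positive, and has bounded moments of every order.

Define $\cW_\Sp(\nu)$ in the same way with chordal diameters. Splitting $\nu$ between two hemispheres and using rotation invariance, we see that the same statements hold for every regular probability measure on $\Sp$. Let $\lambda(z)=2/(1+|z|^2)$. Near $z$, the chordal cutoff $r$ is the Euclidean cutoff $(1+o(1))r/\lambda(z)$. For compactly supported $\nu$, Lemma \ref{conc} and \eqref{ssw} therefore give
\begin{equation}\label{weyl}
\cW_\Sp(\nu)=\cW(\nu)\exp\Big(2q^2\int\ln\lambda\,\dd\nu\Big).
\end{equation}

\subsection{The Coulomb term}
\begin{proposition}\label{coulomb}
There is $C\in(0,\infty)$ such that, for every regular probability measure $\nu$ on $\Sp$,
\[
\E\,\cW_\Sp(\nu)=C\exp\Big(-4\pi q^2\iint G\,\dd\nu\,\dd\nu\Big).
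\]
\end{proposition}
\begin{proof}
First let $\nu$ be smooth, with support in a ball $B_0$ centred at $0$. Statement (C) needs a neutral charge, so we place a compensating charge far away. Fix a smooth radial probability measure on $\{1\le|z|\le2\}$, and let $\nu_R$ be its dilation by a large factor $R$. Set
\[
\Pi_R=\lim_{r\to0}\prod_{\ell\in\Gamma:\,\diam\ell>r}w\big(\nu(\ell)-\nu_R(\ell)\big).
\]
A loop that meets neither $B_0$ nor the annulus carrying $\nu_R$ has weight $w(0)=w(1)=1$.

The product in (C) with $f=2\theta(\nu-\nu_R)$ is the lattice version of $\Pi_R$. At each scale, $\sum(\nu-\nu_R)(\ell)$ has mean zero, by translation invariance and self-duality. So the estimates above show that the lattice products are bounded in $L^2$, and that their small loops contribute a factor close to $1$, uniformly in $\delta$. The remaining factors converge by (B). Put $I(\nu)=\iint\ln|y-z|\,\dd\nu\,\dd\nu$. Since $\nu_R$ is radial, $I(\nu-\nu_R)=I(\nu)-\ln R+C$. Therefore
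\begin{equation}\label{PiR}
R^{2q^2}\,\E\,\Pi_R=C'e^{2q^2I(\nu)},\qquad C'>0.
\end{equation}

Let $U_R$ be defined like $\cW(\nu)$, using only the loops contained in $B(0,R^{1/3})$. Let
\[
V_R=\lim_{r\to0}(r/R)^{-2q^2}\prod w\big(\ind_{\{\ell\text{ surrounds }0\}}-\nu_R(\ell)\big),
\]
where the product is over the loops of diameter larger than $r$ that avoid $B(0,R^{2/3})$. By Lemma \ref{rsw}(b), $R^{2q^2}\Pi_R=U_RV_R$ and $U_R=\cW(\nu)$ with probability tending to $1$. All these variables are bounded in $L^4$. Indeed, Lemma \ref{conc} controls the loops of diameter at most $1$ that meet $B_0$ and, after scaling, those of diameter at most $R/10$ that meet the annulus. Lemma \ref{rsw}(c) controls the others. By Lemma \ref{rsw}(a),
\[
R^{2q^2}\,\E\,\Pi_R=\E\cW(\nu)\,\E V_R+o(1).
\]
As $V_R$ does not depend on $\nu$, \eqref{PiR} gives $\E\cW(\nu)=Ce^{2q^2I(\nu)}$. The proposition follows for such $\nu$ from \eqref{weyl} and $d(y,z)^2=\lambda(y)\lambda(z)|y-z|^2$.

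A general $\nu$ is a weak limit of such measures $\nu_k$, with $H$ and $\alpha$ uniform in $k$. The energies converge. Also $\cW_\Sp(\nu_k)\to\cW_\Sp(\nu)$ in $L^1$, because the estimates on small loops are uniform and almost surely $\nu$ gives no mass to any loop.
\end{proof}

\subsection{The entropy term}\label{secent}
Let $\mathsf m$ be the intensity measure of $\Gamma$. Restricted to the loops around a point $z$, it describes their insides as $z+e^{-t}K$, with $(t,K)$ sampled from $\dd t\otimes\varpi(\dd K)$. Here $K\ni0$ is the inside of a loop of unit diameter, and $\varpi$ has mass $\varsigma$. By Lemma \ref{rsw}(b,c),
\begin{equation}\label{inrad}
\varpi\big(K\not\supset B(0,r)\big)\le Cr^c .
\end{equation}
In the next proposition, $\varphi$ is a Dirichlet GFF in a planar disk and $\varphi_t(z)$ is its average on $\partial B(z,e^{-t})$. We put $\cG_t=e^{\gamma\varphi_t-\gamma^2t/2}\dd z$, $\cG=\lim\cG_t$ and $\cD_t=(\gamma\varphi_t-\gamma^2t)\cG_t$. Finally,
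\[
N_\eps(z)=\int_0^\infty\dd t\int\varpi(\dd K)\,\ind_{\{\cG(z+e^{-t}K)>\eps\}},\qquad \upsilon=\frac\varsigma{2b}=\frac J\sigma .
\]

\begin{proposition}\label{entropy}
Let $f$ be continuous, with support at distance at least $2$ from the boundary. Then $\cD_t(f)$ converges in $L^1$ to a limit $\cD^\varphi(f)$. For a constant $C$ depending only on $\gamma$,
\[
\int f\,(N_\eps+\upsilon\ln\eps)\,\dd\cG\longrightarrow\upsilon\,\cD^\varphi(f)+C\,\cG(f)\qquad\text{in }L^1 .
\]
\end{proposition}
\begin{proof}
Let $\hat\P_z$ be the rooted law, under which the field is shifted by $\gamma$ times its covariance with $\varphi(z)$. We use two standard bounds \cite{BP}. For small $u>0$,
\begin{equation}\label{gmc}
\hat\E_z\,\cG(B(z,r))^u\le Cr^{c},\qquad \hat\P_z\big(\cG(B(z,r))\le\eps\big)\le C\eps r^{-C}.
\end{equation}
Put $T=\eta\ln(1/\eps)$ with $\eta$ small. The first bound gives $\hat\E_zN_\eps(z)^k\le C_kT^k$. By the second and \eqref{inrad}, replacing the indicator in $N_\eps$ by $1$ for $t\le2T$ makes an error $o(1)$ in $L^1(\hat\P_z)$. In particular $N_\eps=\varsigma T+N'+o(1)$, where $N'$ is the part with $t\ge T$.

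\emph{Step 1: one point.} Let $\cF_{z,T}$ be generated by the field outside $B(z,e^{-T})$. We claim that, in $L^1(\hat\P_z)$ and uniformly in $z$,
\begin{equation}\label{onept}
\hat\E_z[N'(z)|\cF_{z,T}]+\varsigma T+\upsilon\ln\eps=\upsilon\big(\gamma\varphi_T(z)-\gamma^2T\big)+C+o(1).
\end{equation}
In this ball the field is $\varphi_T(z)+\gamma\ln(e^{-T}/|\cdot-z|)+\varphi^0+\mathcal H$. Here $\varphi^0$ is an independent Dirichlet GFF, and $\mathcal H$ is harmonic and vanishes at $z$. Replace $\mathcal H$ by an independent $\mathcal H'$ such that $\varphi^0+\mathcal H'$ is a whole-plane GFF. Outside an event whose probability is smaller than any power of $1/T$, we have $|\mathcal H-\mathcal H'|\le e^{-T/2}$ on $B(z,e^{-2T})$. By monotonicity in $\eps$, it suffices to prove \eqref{onept} for the modified field.

For this field, $\ln\cG(z+e^{-t}K)=U_t+\zeta_t(K)$ with $U_t=\gamma\varphi_t(z)-(2+\gamma^2/2)t$. The process $(U_t)_{t\ge T}$ is a Brownian motion with variance $\gamma^2$ and drift $-2b$. The variable $\zeta_t(K)$ is independent of $\cF_{z,T}$ and of $U_t$, and its law does not depend on $t$. By \eqref{inrad} and \eqref{gmc}, $\int\E|\zeta_t(K)|\,\varpi(\dd K)<\infty$. Thus
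\[
\hat\E_z[N'|\cF_{z,T}]=\int\E_\zeta\,g\big(U_T+\zeta(K)-\ln\eps\big)\,\varpi(\dd K),\qquad g(y)=\int_0^\infty\P(\gamma B_t-2bt>-y)\,\dd t .
\]
We have $g(y)=y/(2b)+\gamma^2/(8b^2)$ for $y\ge0$, and $g$ is bounded for $y<0$. The negative arguments contribute $o(1)$. Since $\upsilon U_T+\varsigma T=\upsilon(\gamma\varphi_T(z)-\gamma^2T)$, we obtain \eqref{onept}.

\emph{Step 2: averaging in space.} Draw a square grid of mesh $e^{-T/2}$. The points within $2e^{-T}$ of it contribute $O(Te^{-T/2})$ in $L^1$, and we discard them. On the remaining points consider the signed measure
\[
\Theta=f\big[(N'+\varsigma T+\upsilon\ln\eps-C)\,\cG-\upsilon\cD_T\big].
\]
Let $\cF$ be generated by the field on the grid. As $\cF\subset\cF_{z,T}$, \eqref{onept} gives $\E[\Theta(1)|\cF]\to0$ in $L^1$. Given $\cF$, the masses $\Theta(S)$ of the squares are independent. If $\xi(z)$ has rooted moments $O(T^k)$ of each order $k$, then Jensen's inequality, the Cauchy--Schwarz inequality and \eqref{gmc} give
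\[
\E\Big(\int_S|\xi|\,\dd\cG\Big)^{1+u}\le C\int_S\hat\E_z\big[\cG(S)^u|\xi(z)|^{1+u}\big]\dd z\le C|S|\,T^{2}e^{-cT}
\]
for small $u$. The same holds with $\cG_T$ in place of $\cG$. By the von Bahr--Esseen inequality, $\Theta(1)-\E[\Theta(1)|\cF]$ is $O(e^{-cT})$ in $L^{1+u}$.

The same argument applies to $f(\cD_{T'}-\cD_T)$ for $T\le T'\le T+1$, whose conditional mean vanishes away from the grid. So $\cD_T(f)$ is Cauchy in $L^1$, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{cont}}
On a bounded part of the stereographic chart, the law of $\varphi=X+Q\ln\lambda$ is absolutely continuous with respect to that of a Dirichlet GFF in a larger disk. The comparison of $\cD_{T'}$ and $\cD_T$ above applies equally to geodesic circles, because the uniform measure on such a circle is harmonic measure from its centre. The geodesic radius $\eps$ corresponds to the Euclidean conformal radius $(1+O(\eps^2))\eps/\lambda$. Since $\gamma Q-\gamma^2=2b$, the limit $\cD$ exists and equals $\cD^\varphi-2b\ln\lambda\;\cG$.

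Call a loop small if its chordal diameter is at most $1/10$; it then has a well defined inside on $\Sp$. Let $N^\Sp_\eps(z)$ be the $\mathsf m$-measure of the small loops around $z$ with $\cG(\ell)>\eps$. As $\eps\to0$, $N_\eps^\Sp-N_\eps$ tends to $C-\varsigma\ln\lambda$, locally boundedly. Recall that $\varsigma=2b\upsilon$. Proposition \ref{entropy}, used in two charts with a partition of unity, gives
\[
\int N^\Sp_\eps\,\dd\mu+\upsilon\ln\eps\longrightarrow\upsilon\,\frac{\cD(\Sp)}{\cG(\Sp)}+C\qquad\text{in probability}.
\]
By monotonicity we may replace $\eps$ by the random value $\eps\cG(\Sp)$. The integral then equals $\E[\Lambda_\eps|X]$, where $\Lambda_\eps$ is the sum of $\mu(\ell)\ind_{\{\mu(\ell)>\eps\}}$ over the small loops.

Almost surely $\mu$ is regular. Apply Lemma \ref{conc} scale by scale, given $X$. It shows that $\Lambda_\eps-\E[\Lambda_\eps|X]$ has the same limit as the centred sum cut off by diameter. The sum of $\ln w(\mu(\ell))-\sigma\mu(\ell)$ over the small loops converges absolutely, and there are finitely many other loops. Since $\sigma\upsilon=J$, the limit $W_\infty$ exists and
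\[
W_\infty=C\,\cW_\Sp(\mu)\,\exp\Big(J\Big(\frac{\cD(\Sp)}{\cG(\Sp)}-\ln\cG(\Sp)\Big)\Big).
\]
We conclude with Proposition \ref{coulomb} and \eqref{SM}, because $-4\pi q^2=8\pi\beta$ and $J=-2\beta/(1-\gamma^2/4)$.\qed

\section{Volumes and small loops in a disk}\label{secdisk}

\subsection{Setup and results}
The \emph{children} of a disk are the disks $\fd_i$ inside its outermost loops. We write $p_i$ for their perimeters and $A_i$ for their volumes. Given the part of the disk outside them, which we call the first generation, the children are independent with laws $\P_{p_i}$. Set
\[
Mf(p)=\E_p\sum_if(p_i),\qquad v_p=(1+p)^{2-2b},\qquad p_y=\lceil y^{1/(2-2b)}\rceil,\qquad \hat A=A-\max_iA_i .
\]
Thus $v_p$ is the typical volume at perimeter $p$, and $p_y$ is the typical perimeter at volume $y$. The next proposition is proved in Appendix \ref{app}. Analogues for the rigid loop model appear in \cite{Bu,CCM,ADH}.

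\begin{proposition}\label{eigen}
(i) For $0\le\alpha<1/2$ there is a function $e_\alpha$, zero at $0$ and positive elsewhere, with
\[
Me_\alpha=\frac{\cos\theta}{\cos\pi\alpha}\,e_\alpha,\qquad e_\alpha(p)\sim p^{2-b+\alpha}\quad(\alpha>0),\qquad e_0(p)\sim p^{2-b}\ln p .
\]
(ii) $\E_pA\asymp v_p$, and $\P_p(A>y)\le C_s(v_p/y)^s$ for $0\le s<\rho$. In particular $\P_p(A>cv_p)\ge c$.
\end{proposition}

The rest of this section proves the following statement, which also provides the function $d$ of Theorem \ref{disc}.

\begin{proposition}\label{diskconc}
There is a nondecreasing function $d$, zero on $(0,1)$, such that for all $m\ge1$ and $p\ge0$:
\begin{itemize}
\item[(i)] $\P_p(\hat A\le m)\le Ce^{-cp/p_m}$.
\item[(ii)] $d_{m}-d_{m/2}\le C$, and $d_{R_0m}-d_m\ge c$ for some fixed $R_0$.
\item[(iii)] For $\delta>0$ and $y\ge0$, $\ \P_p\big(|\Sigma_m-d_mA|>\delta A+ym\big)\le C_\delta e^{-c_\delta y}$.
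\end{itemize}
\end{proposition}

\subsection{Disks as sequences of independent blocks}
We recall Sheffield's encoding \cite{S}, in the form developed in \cite{BLR,BDS}. Take an i.i.d.\ word indexed by $\mathbb Z$. Its letters are the burgers $\mathsf h,\mathsf c$, with probability $\frac14$ each, the orders $\mathsf H,\mathsf C$, with probability $\frac1{2(n+2)}$ each, and the order $\mathsf F$. The orders $\mathsf H$ and $\mathsf C$ consume the latest available burger of their type. The order $\mathsf F$ consumes the latest available burger of either type. Almost surely all letters are matched. An \emph{$\mathsf F$-interval} runs from a burger to the $\mathsf F$ that consumes it. Two such intervals are nested or disjoint.

The \emph{blocks} of a word are its maximal $\mathsf F$-intervals and its remaining letters. The blocks of the word on $(-\infty,-1]$, read from right to left, are i.i.d. A block has \emph{colour} $\mathsf h$ if it is $\mathsf h$, $\mathsf H$, or an $\mathsf F$-interval starting with $\mathsf c$. Otherwise it has colour $\mathsf c$. Its \emph{jump} is its number of orders minus its number of burgers. We write $\|B\|$ for the number of burgers in $B$.

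Let $B_1,B_2,\dots$ be the blocks of colour $\mathsf h$. Let $S_k$ be the sum of the first $k$ jumps, and $\tau$ the hitting time of $-1$. The words $B_\tau\cdots B_1$ with $\tau=p+1$ are in bijection with the disks of perimeter $p$. The probability of such a word is $\frac12(2x)^p$ times the weight of the disk. Burgers correspond to vertices, and $\mathsf F$-intervals to loops. If $I$ is an $\mathsf F$-interval, the disk inside its loop is encoded by the blocks of $I$ minus its last letter whose colour is the first letter of $I$.

By (D), $\P(\tau=p+1)\sim cp^{b-2}$. The jumps are at least $-1$, so $u=\E z^\tau$ satisfies $\E u^{S_1}=1/z$. This gives $\E u^{S_1}-1\sim c(1-u)^\rho$ as $u\uparrow1$. The stable local limit theorem yields $\sup_j\P(S_k=j)\le Ck^{b-1}$. By the cycle lemma, $\P(S_{p+1}=-1)\asymp (1+p)^{b-1}$. Moreover, up to a cyclic shift, conditioning on $\tau=p+1$ is the same as conditioning on $S_{p+1}=-1$. We obtain the following comparison.
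\begin{quote}
(H) The blocks of a disk with law $\P_p$, $p\ge1$, can be split into two halves, each of which has a density at most $C$ with respect to i.i.d.\ blocks.
\end{quote}
Under $\P_p$, both events $\{A\le Cv_p\}$ and $\{A\ge cv_p\}$ have probability bounded below. By (H), so do the corresponding events for the number of burgers in $p/2$ i.i.d.\ blocks. Taking $v_p\asymp y$, we deduce
\begin{equation}\label{lap}
1-\E e^{-\|B_1\|/y}\asymp y^{-\rho/2},\qquad y\ge1 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{diskconc}(i)]
The largest child lies in a single block. If $\hat A\le m$, one of the two halves therefore has at most $m$ burgers. By (H) and \eqref{lap}, this has probability at most $C(1-c/p_m)^{p/2}$.
\end{proof}

\subsection{The nesting depth in the stationary word}
Condition the letter at $0$ to be a burger, and number the burgers by $j\in\mathbb Z$. Each burger and the orders that immediately follow it form a \emph{group}. The groups are i.i.d. Let $N_m(j)$ be the number of loops around burger $j$ with $|\ell|\le m$, and define
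\[
d_m=\E N_m(0).
\]

\begin{proof}[Proof of Proposition \ref{diskconc}(ii)]
Read the word leftwards from an $\mathsf F$. The colours of the blocks are fair coin flips, and the interval ends when one of the two walks hits $-1$. The disk inside its loop thus has law $\sum_p\pi_p\P_p$, where $\pi_p\asymp\P(\tau=p+1)\P(\tau>p)\asymp(1+p)^{2b-3}$. By stationarity,
\begin{equation}\label{mtp}
\E\sum_{\ell\text{ around }0}f(\text{disk inside }\ell)=\frac n{n+2}\sum_p\pi_p\,\E_p[Af].
\end{equation}
Keeping the terms where $v_p$ is a large multiple of $m$, we get $d_{R_0m}-d_m\ge c$ from Proposition \ref{eigen}(ii).

Take $0<\alpha<b$, $s=(2-b+\alpha)/(2-2b)\in(1,\rho)$ and $\kappa=\cos\theta/\cos\pi\alpha<1$. By Proposition \ref{eigen}, a disk has a descendant of generation $k\ge1$ with volume above $m$ with probability at most $C\kappa^k(v_p/m)^s$. Apply \eqref{mtp} to the outermost loop around $0$ with $|\ell|\le2m$:
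\begin{equation}\label{scaletail}
\P\big(N_{2m}(0)-N_m(0)>k\big)\le Cm\sum_p\pi_p\min\big(1,\kappa^k(v_p/m)^s\big)\le C\kappa^{k/s}.
\end{equation}
Together with $N_2\le2$, this proves the upper bound.
\end{proof}

The variables $N_m(j)$ do not have a finite range of dependence, because a small loop can have a long interval. However, at most one loop around $j$ is affected. Let $N_{m,L}(j)$ count the loops around $j$ with $|\ell|\le m$ whose interval satisfies $\|I\|\le Lm$. Let $\chi_{m,L}(j)$ be the indicator that no $\mathsf F$-interval containing $j$ has $m<\|I\|\le Lm$. Both depend only on the groups within distance $Lm$ of $j$, and
\begin{equation}\label{plusone}
N_{m,L}\le N_m\le N_{m,L}+\chi_{m,L}.
\end{equation}
To see this, let $I_1\subset I_2\subset\cdots$ be the $\mathsf F$-intervals containing $j$, and let $I_0=\{j\}$. The block of $I_k$ that contains $j$ is $I_{k-1}$. If the loop of $I_k$ surrounds $j$, then $\|I_{k-1}\|\le|\ell|\le\|I_k\|$. A loop counted in $N_m$ and not in $N_{m,L}$ thus has $\|I_{k-1}\|\le m$ and $\|I_k\|>Lm$. This determines $k$ and forces $\chi_{m,L}=1$.

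Next we show that
\begin{equation}\label{chi}
\E\chi_{m,L}(0)\le CL^{-c}.
\end{equation}
If $-j_0\le j<0$ and $\chi_{m,L}(j)=1$, then the block of $j$ has at most $m$ or more than $Lm$ burgers. By \eqref{lap}, the mean number of blocks needed to reach $j_0$ burgers is at most $Cj_0^{\rho/2}$. Wald's identity and \eqref{lap} give
\[
j_0\,\E\chi_{m,L}(0)\le Cj_0^{\rho/2}\big(m^{1-\rho/2}+j_0(Lm)^{-\rho/2}\big).
\]
Since $\rho<2$, the choice $j_0=\lceil\sqrt Lm\rceil$ proves \eqref{chi}.

\begin{proof}[Proof of Proposition \ref{diskconc}(iii)]
We use an elementary bound. Let $(Y_j)$ be stationary and nonnegative, with $\E e^{cY_0}\le C$, and suppose that $Y_j$ depends on the groups within distance $r\ge1$ of $j$. For $\delta\le1\le y$, outside an event of probability $C\delta^{-2}e^{-cy}$,
\begin{equation}\label{chern}
\Big|\sum_{j=-k}^{-1}(Y_j-\E Y_0)\Big|\le\delta k+\frac{yr}\delta\qquad\text{for all }k .
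\end{equation}
Indeed, the averages over consecutive stretches of length $\lceil3r\rceil$ have a bounded exponential moment, by Jensen's inequality. Those of even rank are independent, and so are those of odd rank. When $k$ is a multiple of this length, Chernoff's bound gives a failure probability $Ce^{-c(y+\delta^2k/r)}$. We sum over these $k$ and interpolate using $Y_j\ge0$.

Choose $L$ with $\E\chi_{m,L}\le\delta$. For $r_i=2^{-i}m\ge1$, put $Y^i=N_{r_i,1}-N_{r_i/2,1}$. These variables add up to $N_{m,1}$. They have uniform exponential tails by \eqref{scaletail} and \eqref{plusone}. Apply \eqref{chern} to $Y^i$ with parameters $2^{-i/4}\delta$ and $2^{i/4}y$. Apply it also to the $\{0,1\}$-valued variables $N_{m,L}-N_{m,1}$ and $\chi_{m,L}$, with $r=Lm$. The errors and the failure probabilities are summable in $i$.

Let $N^-_m(j)\le N_m(j)$ count only the loops whose interval lies to the left of $0$. Any other interval containing $j<0$ has at least $|j|$ burgers. Hence
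\[
N_{m,L}(j)-N^-_m(j)\le\ind_{\{|j|\le Lm\}}+\sum_{i:\,r_i\ge|j|}Y^i_j .
\]
By \eqref{chern}, the right side sums over $j<0$ to at most $C_\delta ym$. Using \eqref{plusone}, we find that outside an event of probability $C_\delta e^{-cy}$,
\[
\Big|\sum_{j=-k}^{-1}(N^-_m(j)-d_m)\Big|\le C\delta k+C_\delta ym\qquad\text{for all }k .
\]
Take for $k$ the number of burgers in a given number of initial blocks. The left side is then $|\Sigma_m-d_mA|$ for these blocks. Both $\Sigma_m$ and $A$ are additive over blocks, and their joint law for one block does not depend on its colour. We conclude by applying (H) to the two halves of the disk.
\end{proof}

\section{Uniform integrability: proof of Theorem \ref{disc}}\label{secui}

\subsection{Decomposition of the proof}
We cut the sphere into two disks and use \eqref{cut}. Put
\[
s_*=\frac{2-b}{2-2b}\in(1,\rho),\qquad T_y(p)=\min\big(1,(v_p/y)^s\big),
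\]
where $s\in(s_*,\rho)$ will be decreased finitely many times. Suppose that $y\ge1/2$, that $\E_pf\le T_y(p)$, and that $\E_pf'\le u^{2-b}+u^2$ with $u=(1+p)/p_y$. Up to a constant, the last condition holds if $\E_pf'\le T_y(p)$. Then
\begin{equation}\label{ring}
\sZ\Big[\sum_\ell f(\fd)f'(\fd');\,A\le2m\Big]\le Cm\sum_p(1+p)^{2b-5}\,T_y(p)\,(u^{2-b}+u^2)\le Cm\,y^{-1-\rho}.
\end{equation}
The first inequality uses (D) and the fact that $\frac p{p+p'}\binom{p+p'}p2^{-p-p'}$ is a negative binomial law in $p'$ with mean $p$. The second uses $s>s_*$. Summing over $p$ first shows that the terms with $1+p'\le\eta p_y$ contribute at most $C\eta^cmy^{-1-\rho}$.

Section \ref{sub} treats loop weights strictly below $2/n$ in a disk. Section \ref{largest} transfers this to the sphere and proves (i) and (ii). Section \ref{neck} treats the loops whose weight can reach $2/n$ and proves (iii).

\subsection{Subcritical weights}\label{sub}
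Given $m_0\ge1$, let $k$ be the number of loops of a disk with $|\ell|>m_0$. Define
\[
U=\bar w^{\,k}\exp\Big(\frac t{m_0}(\Sigma_{m_0}-d_{m_0}A)\Big)\ind_{\{A\le Rm_0\}} .
\]

\begin{lemma}\label{subcrit}
Let $1\le\bar w<2/n$. There are $t_0>0$ and $s>s_*$ with the following property. For $0\le t\le t_0$ and $R\ge1$, there are $C,K$ such that, for all $m_0,p,y$,
\[
\E_p[U;A>y]\le CT_y(p),\qquad \E_p\big[Ue^{-KA/m_0}\big]\le1 .
\]
\end{lemma}
The constant $1$ in the second bound lets us multiply it over any number of children.

\begin{proof}
\emph{Step 1: a sufficient condition.} It is enough to prove that
\begin{equation}\label{suff}
\E_p\big[(U-1)_+;\,y/2<A\le y\big]\le C\frac y{m_0}\,T_y(p)\qquad\text{for }y\in2^{\mathbb Z}m_0,\ y\le2Rm_0 .
\end{equation}
The first bound then follows by summation, using Proposition \ref{eigen}(ii). Since $s>1$, summation also gives
\[
\E_p\big[(U-1)_+e^{-KA/m_0}\big]\le\frac CK\min(1,Kv_p/m_0).
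\]
On the other hand $1-\E_pe^{-KA/m_0}\ge c\min(1,Kv_p/m_0)$. This proves the second bound for large $K$.

\emph{Step 2: the case $t=0$.} Choose $0<\alpha<b$ with $\bar w\cos\theta<\cos\pi\alpha$, and let $s=(2-b+\alpha)/(2-2b)$. We argue by induction on $R\in\{1,2,4,\dots\}$, for all $\bar w$ at once. For $R=1$ we have $U\le1$. Suppose that the lemma holds for $R$, with constant $K$. Set
\[
\Xi(p)=\E_p\big[\bar w^{\,k}e^{-(K+\ln\bar w)A/m_0};\,Rm_0<A\le2Rm_0\big].
\]
A child of volume at most $Rm_0$ contributes a factor of conditional mean at most $1$. This includes the loop around it, thanks to the term $\ln\bar w$. There are three cases.
\begin{itemize}
\item All children have volume at most $m_0$. Then $k=0$, and the contribution is at most $\P_p(A>m_0)\le Cm_0^{-s}e_\alpha(p)$.
\item The largest child has volume in $(m_0,Rm_0]$. By induction the contribution is at most $Cm_0^{-s}Me_\alpha(p)$.
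\item One child has volume above $Rm_0$. It is unique, and the contribution is at most $\bar wM\Xi(p)$.
\end{itemize}
We iterate the third case. Volumes decrease strictly, so the iteration ends, and
\[
\Xi\le Cm_0^{-s}\sum_{j\ge0}(\bar wM)^je_\alpha\le C(v_p/m_0)^s .
\]
The same type of bound holds for a slightly larger $\bar w$. H\"older's inequality and Proposition \ref{diskconc}(i) then give $\Xi\le C$. This proves \eqref{suff} for $2R$.

\emph{Step 3: small $t$.} For $y>m_0$, use H\"older's inequality with an exponent close to $1$ on $\bar w^k$. Step 2 bounds this factor. Proposition \ref{diskconc}(iii) with $\delta=1$ bounds the other if $t_0$ is small. For $y\le m_0$, put $Y=\frac ty(\Sigma_y-d_yA)_+$. On $\{A\le y\}$ we have $k=0$ and $\Sigma_{m_0}=\Sigma_y$. Since $d_{m_0}\ge d_y$, convexity gives
\[
(U-1)_+\le e^{yY/m_0}-1\le\frac y{m_0}e^Y .
\]
Now \eqref{suff} follows from H\"older's inequality and Propositions \ref{eigen}(ii) and \ref{diskconc}(iii).
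\end{proof}

\subsection{Cutting along the largest loop}\label{largest}
We now work on $\cA_m$, with $m_0=\eps_0m\ge1$ for a fixed $\eps_0<1/10$, and $R=2/\eps_0$. The \emph{neck} is the set of loops with $|\ell|>A/3$. Let $\mathsf n$ be its size, and let $k$ be the number of other loops with $|\ell|>m_0$. Set
\[
G=\bar w^{\,k}\exp\Big(\frac t{m_0}(\Sigma_{m_0}-d_{m_0}A)\Big).
\]
We assume that Lemma \ref{subcrit} applies to both $U$ and $U^{1+\eta_0}$, for some $\eta_0\in(0,1)$.

\begin{lemma}\label{large}
Let $\ell^*$ be a loop with the largest $|\ell|$. For $1\le y\le m$,
\[
\sZ\big[\bar w^{\,\mathsf n}G;\ \cA_m,\ |\ell^*|\le y\big]\le Cm^{-\rho}e^{-cm/y}.
\]
\end{lemma}
\begin{proof}
Summing over dyadic values, we may assume that $y/2<|\ell^*|\le y$. Cut along $\ell^*$, and let $\fd$ be the smaller disk. By maximality, the inside of every other loop in its disk is its smaller side. Hence $\bar w^{\mathsf n}G\le CU(\fd)U(\fd')$.

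The disk $\fd'$ belongs to the event $E$ that $A\ge m/2$ and that no loop has $|\ell|>y$. On $E$ we have $\Sigma_{R_0y}=\Sigma_y$, whereas $d_{R_0y}-d_y\ge c$. Proposition \ref{diskconc}(iii) gives $\P_p(E)\le Ce^{-cm/y}$. Interpolating with Proposition \ref{eigen}(ii), we get $\P_p(E)\le Ce^{-cm/y}T_y(p)$. By H\"older's inequality and Lemma \ref{subcrit} for $U^{1+\eta_0}$, the same bound holds for $\E_p[U;E]$. Also $\E_p[U;A>y/2]\le CT_y(p)$. So \eqref{ring} gives the bound $Cmy^{-1-\rho}e^{-cm/y}$, which suffices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}(i)]
On $\cA_m$ we always have $|\ell^*|\le m$. Lemma \ref{large} with $t=0$ and $y=m$ gives the upper bound. For the lower bound, let $\mathcal N$ be the number of loops whose two sides both have between $m$ and $R_1m$ vertices. For large $R_1$, \eqref{cut} and Proposition \ref{eigen}(ii) give $\sZ[\mathcal N]\ge cm^{-\rho}$. Lemma \ref{large} with $\bar w>1$ and $\eps_0$ small, used on finitely many windows, gives $\sZ[\mathcal N^2]\le Cm^{-\rho}$. By the Cauchy--Schwarz inequality, $\sZ(\mathcal N\ge1)\ge cm^{-\rho}$.
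\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}(ii)]
By Lemma \ref{large}, we may assume that $|\ell^*|>\eta m$ for a small fixed $\eta>\eps$. Cut along $\ell^*$. Both $A$ and $\Sigma_y$, for $y\le\eps m$, are sums over the two disks. So one disk has $A>\eta m$ and $|\Sigma_y-d_yA|>\delta A$ for some $y=2^{-i}\eps m$. By Proposition \ref{diskconc}(iii), summed over $i$, this has probability at most $Ce^{-c\eta/\eps}$. Interpolating as above, we may multiply this bound by $T_{\eta m}(p)$. We apply \eqref{ring} and let $\eps\to0$.
\end{proof}

\subsection{The critical neck}\label{neck}
\begin{lemma}\label{necklem}
The quantity $m^\rho\,\sZ[(2/n)^{\mathsf n}G;\ \cA_m,\ \mathsf n>j]$ is bounded uniformly in $m$ and $j\ge0$. It tends to $0$ as $m\to\infty$ and then $j\to\infty$.
\end{lemma}
\begin{proof}
\emph{Step 1: a killed Markov chain.} The loops are the edges of a tree whose nodes are the regions between them. Three disjoint sides cannot each have more than $A/3$ vertices, so the neck is a path in this tree. Cut along one of its end loops. The disk $\fd$ contains no loop of the neck. The other disk starts a chain $\fd'=\fd^{1}\supset\dots\supset\fd^{\mathsf n}$, in which each disk is a child of the previous one. The inside of any loop outside the neck is its smaller side.

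Put $V=Ue^{-KA/m_0}$, with $K$ such that $\E_pV^{1+\eta_0}\le1$. The total volume is at most $2m$, so
\[
G\le C\,U(\fd)\,U(\fd^{\mathsf n})\prod V(\fd''),
\]
where $\fd''$ runs over the children of $\fd^1,\dots,\fd^{\mathsf n-1}$ that are not in the chain. Both $\fd$ and $\fd^{\mathsf n}$ have volume above $m/3$, so each contributes at most $CT_m$. The contribution of $\fd'$ is therefore at most $C\sum_{l\ge j}(\frac2n\tilde M)^lT_m$, where
\[
\tilde Mf(p)=\E_p\Big[\sum_{i:\,p_i\ge1}f(p_i)\,\ind_{\{A-A_i\le2m\}}\prod_{i'\ne i}V(\fd_{i'})\Big]\le\E_p\Big[\varrho\sum_{i:\,p_i\ge1}f(p_i)\Big].
\]
Here $\varrho=\P(\hat A\le2m\,|\,\text{first generation})^{\eta_0/(1+\eta_0)}\le1$, and the inequality is H\"older's.

By Proposition \ref{eigen}(i), $\sP f=\frac2nM(e_0f)/e_0$ is a Markov kernel on $\{1,2,\dots\}$. Define $\tilde\sP\le\sP$ in the same way from $\tilde M$. We have $\sum_ie_0(p_i)/e_0(p)\le C(1+\sum_iv_{p_i}/v_p)^{s}$. By Proposition \ref{eigen}(ii) and Jensen's inequality, this is bounded in $L^{1+c}$. Proposition \ref{diskconc}(i) then provides a constant $\Lambda$ such that
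\begin{equation}\label{kill}
\tilde\sP1(p)\le1/4\qquad\text{for }p\ge\Lambda p_m .
\end{equation}

\emph{Step 2: its Green function.} Put $\bar e=e_0/e_0(p_m)$ and
\[
\psi_\alpha(p)=\frac{e_\alpha(p)}{e_\alpha(p_m)\,\bar e(p)}\asymp\Big(\frac p{p_m}\Big)^\alpha\frac{\ln(1+p_m)}{\ln(1+p)},\qquad\text{so that}\qquad\sP\psi_\alpha=\frac{\psi_\alpha}{\cos\pi\alpha}.
\]
Fix $\alpha\in(0,1/4)$ so small that $T_m\le C\bar e\min(1,\psi_\alpha)$ for $p\ge1$. For large $L$ we have $(\psi_\alpha-L)_+\le CL^{-1}\psi_{2\alpha}$. For $p\le\Lambda p_m$ we have $\psi_{2\alpha}\le C\psi_\alpha$. If $L$ is large enough, it follows that
\[
\sP\min(\psi_\alpha,L)\ge(1+c)\psi_\alpha\qquad\text{for }p\le\Lambda p_m .
\]
The function $g=2L-\min(\psi_\alpha,L)$ takes values in $[L,2L]$. By the last display and \eqref{kill}, it satisfies $\tilde\sP g\le g-c\min(1,\psi_\alpha)$ everywhere. Hence $\sum_l\tilde\sP^l\min(1,\psi_\alpha)\le C$, and
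\[
\sum_{l\ge j}\Big(\frac2n\tilde M\Big)^lT_m\le C\,\bar e\;\tilde\sP^j1 .
\]
Since $\bar e\le C(u^{2-b}+u^2)$ with $u=(1+p)/p_m$, \eqref{ring} gives the uniform bound.

\emph{Step 3: long necks.} By the sentence after \eqref{ring}, it remains to show that $\tilde\sP^j1(p)\to0$ as $m\to\infty$ and then $j\to\infty$, uniformly in $p\ge\eta p_m$. Consider the law of $\ln(p'/p)$ under $\sP(p,\cdot)$ as $p\to\infty$. The eigenvalue equations and the asymptotics of the $e_\alpha$ show that every vague limit has Laplace transform $1/\cos\pi\alpha$ for $0<\alpha<1/2$. Here a larger $\alpha$ controls the right tail, and $\psi_\alpha(p')/\psi_\alpha(p)\le C(p'/p)^{\alpha/2}$ for $p'\le p$ controls the left tail. So this law converges to the symmetric density $1/(2\pi\cosh(y/2))$.

For fixed $j$, the first $j$ steps of $\ln(p/p_m)$ are thus asymptotically those of a recurrent random walk started above $\ln\eta$. Fix $i$. The $\sP$-probability of making fewer than $i$ visits to $[\Lambda p_m,\infty)$ before time $j$ tends to $0$ in our double limit. By \eqref{kill}, the paths with at least $i$ visits have $\tilde\sP$-mass at most $4^{-i}$. As $i$ is arbitrary, the lemma follows.
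\end{proof}

\begin{proof}[Proof of Theorem \ref{disc}(iii)]
On $\cA_m$, the bounds on $w$ and the inequality $d_{m_0}\le d_m$ give
\[
W_m\le(2/n)^{\mathsf n}G_*,\qquad G_*=w(\tfrac13)^k\big(1+e^{\sigma(\Sigma_{m_0}-d_{m_0}A)/m}\big)\ge1 .
\]
Choose $\eta_0$ with $w(\frac13)^{(1+\eta_0)^2}<2/n$, and let $\bar w=w(\frac13)^{1+\eta_0}$. Then $G_*^{1+\eta_0}$ is at most twice the sum of the variables $G$ for $t=0$ and for $t=(1+\eta_0)\sigma\eps_0$. Lemmas \ref{large} and \ref{necklem} apply to both if $\eps_0$ is small. On $\{\mathsf n\le j\}\cap\cA_m$, Lemma \ref{large} bounds $W_m$ in $L^{1+\eta_0}(m^\rho\sZ)$. By Lemma \ref{necklem}, the contribution of $\{\mathsf n>j\}$ is bounded, and it is small when $j$ is large.
\end{proof}

\appendix
\section{Proof of Proposition \ref{eigen}}\label{app}

\subsection*{The mean operator}
The part of a disk outside the rings of its outermost loops is a Boltzmann map \cite{BBG}, with face weights
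\[
g_k=n\sum_{p'\ge0}\binom{k+p'-1}{p'}x^{k+p'}F_{p'} .
\]
We use the classical formulas for pointed disks and for cylinders \cite{BG,Ey}. For Boltzmann maps with finite partition functions, face weights $g_k$ and vertex weight $t$, there are numbers $\mathsf R>0$ and $\mathsf S\ge0$, nondecreasing in the weights, such that
\begin{equation}\label{boltz}
\partial_tF_p=c_0(p),\qquad\partial_{g_k}F_p=\frac1k\sum_{j\ge1}j\,c_j(p)c_j(k),\qquad c_j(p)=[\zeta^j]\big(\mathsf S+\mathsf R(\zeta+\zeta^{-1})\big)^p .
\end{equation}
Put $y_\pm=\mathsf S\pm2\mathsf R$. The growth rate of $F_p$ is $y_+$, so in our case $y_+=1/(2x)$ by (D). Also $\mathsf S>0$ because $g_1>0$, and so $|y_-|<y_+$. If $H_p=F_pf(p)$, then $F_pMf(p)=n(\sK H)_p$, where
\[
(\sK H)_p=\sum_k\partial_{g_k}F_p\sum_{p'}\binom{k+p'-1}{p'}x^{k+p'}H_{p'} .
\]

Suppose that $|H_p|\le Cy_+^p(1+p)^\alpha$ for some $\alpha<1/2$. Set $\Omega_H(z)=\sum_{p\ge1}H_pz^{-p}/p-H_0\ln z$. Then
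\[
\sum_k\frac{y^k}k\sum_{p'}\binom{k+p'-1}{p'}x^{k+p'}H_{p'}=\Omega_H(2y_+-y)-\Omega_H(2y_+).
\]
Under the substitution $y=\mathsf S+\mathsf R(\zeta+\zeta^{-1})$, this function is integrable on the unit circle. Call its Fourier coefficients $f_j$. For $z=\mathsf S+\mathsf R(\zeta+\zeta^{-1})$ with $|\zeta|$ large and $j\ge1$, we have $\sum_pc_j(p)z^{-p}/p=\zeta^{-j}/j$. By \eqref{boltz}, $\Omega_{\sK H}=\sum_{j\ge1}f_j\zeta^{-j}$. In other words, $\Omega_{\sK H}$ is the unique function in the Hardy space $H^1(\{|\zeta|>1\})$ that vanishes at infinity and satisfies
\begin{equation}\label{RH}
\Omega_{\sK H}(y+i0)+\Omega_{\sK H}(y-i0)=\Omega_H(2y_+-y)+\text{const},\qquad y_-<y<y_+ .
\end{equation}
We solve this with the parametrization $\cosh\tau=(y_+-y_-)/(z-y_+)$, as is usual for loop models \cite{K,BBG}. If $2y_+-y$ has parameter $\tau(y)>0$, the two sides of the cut at $y$ have parameters $\tau(y)\pm i\pi$. Even analytic functions on $\{|\mathrm{Im}\,\tau|<\pi\}$ define analytic functions of $z$ off the cut.

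\subsection*{Proof of (i)}
Define $H^\alpha$, with $H^\alpha_0=0$, by $\Omega_{H^\alpha}=\cosh(\alpha\tau)+\text{const}$ for $\alpha>0$ and $\Omega_{H^0}=\tau^2+\text{const}$. These functions belong to the Hardy space when $\alpha<1/2$. By \eqref{RH}, $\sK H^\alpha=H^\alpha/(2\cos\pi\alpha)$. Cauchy's formula shows that $H^\alpha_p$ is a positive multiple of
\[
p\int_{y_-}^{y_+}y^{p-1}\sinh(\alpha\tau(y))\,\dd y,
\]
with $\tau(y)$ in place of $\sinh(\alpha\tau(y))$ when $\alpha=0$. The integral is positive, because $\tau(y)$ is increasing and $|y_-|<y_+$. As $p\to\infty$, $H^\alpha_p\sim cy_+^pp^\alpha$ for $\alpha>0$, and $H^0_p\sim cy_+^p\ln p$. By (D), a multiple of $H^\alpha_p/F_p$ has the properties required of $e_\alpha$.

\subsection*{Proof of (ii)}
Counting the vertices generation by generation gives $F_p\E_pA=\sum_{l\ge0}((n\sK)^lc_0)_p$. Define a sequence $H$ with $H_0=1$ by
\[
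\sum_pH_pz^{-p-1}=\frac1{\cos(\theta/2)\,(z-y_+)}\;\frac{\sinh((1-b)\tau)}{\sinh\tau}.
\]
The singularity at $y_+$ is of order $(z-y_+)^{b-1}$, so $H_p\sim cy_+^pp^{-b}$. A direct check on the derivative shows that $\Omega_H(y+i0)+\Omega_H(y-i0)-n\Omega_H(2y_+-y)$ is constant on the cut. The function $\Omega_{c_0}=-\ln(\mathsf R\zeta)$ has constant real part there. So \eqref{RH} gives $H=c_0+n\sK H$. For $0<\alpha<b$ we have $|H_p|\le CH^\alpha_p$ when $p\ge1$, and $H^\alpha$ is an eigenvector of $n\sK$ with eigenvalue less than $1$. Thus $(n\sK)^lH\to0$, and $H_p=F_p\E_pA$. This proves $\E_pA\asymp v_p$.

For the tail, let $y$ be large and give each vertex the weight $t=e^{-1/y}$. We mark the corresponding quantities with $t$. Integrate the first formula of \eqref{boltz} in the vertex weight. Since $c_0(p)$ is a moment of the arcsine law on $[y_-,y_+]$, we get $F_{2p}^t\le(y_+^t)^pF^t_p$ for even $p$. By Jensen's inequality, $F^t_{2p}\ge F_{2p}e^{-Cv_p/y}$. Taking $p\asymp p_y$ gives $y_+-y^t_+\le C/p_y$. By monotonicity, $\mathsf S-\mathsf S^t$ and $\mathsf R-\mathsf R^t$ obey the same bound.

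The expressions in \eqref{boltz} are homogeneous polynomials in $\mathsf S,\mathsf R$ with nonnegative coefficients. So passing to the weight $t$ decreases $\partial_{g_k}F_p$ by a fraction at most
\[
\min\big(1,C(p+k)/p_y\big)\le C\big((p+k)/p_y\big)^{b+\alpha},
\]
and similarly for $c_0(p)$. In the definition of $\sK$, the index $p'$ is weighted by a negative binomial law of mean $k$. Up to a constant, the factor $k^{b+\alpha}$ therefore turns $H$ into $H^\alpha$. Also $p^{b+\alpha}H_p\le CH_p^\alpha$.

The sequence $H^t_p=F_p\E_p[At^A]$ satisfies $H^t=tc_0^t+n\sK^tH^t$. Subtract this from the equation for $H$, and note that $H_0-H^t_0\le1/y\le Cp_y^{-b-\alpha}$. The sequence $\Delta=(H-H^t)\ind_{\{p\ge1\}}$ then satisfies
\[
\Delta\le Cp_y^{-b-\alpha}H^\alpha+n\sK\Delta .
\]
Iterating gives $\Delta\le Cp_y^{-b-\alpha}H^\alpha$. Since $\Delta_p\ge cyF_p\,\P_p(A>y)$, we obtain $\P_p(A>y)\le C(v_p/y)^s$ with $s=(2-b+\alpha)/(2-2b)$. This exponent tends to $\rho$ as $\alpha\uparrow b$. The last assertion of (ii) follows from the uniform integrability of $A/v_p$.\qed

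\end{document}
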